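\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\IS}{\mathrm{IS}}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\me}{\mathsf{me}}
\newcommand{\you}{\mathsf{you}}
\newcommand{\one}{\mathbf{1}}

\title{Sharp Linear-Degree Sum-of-Squares Lower Bounds\\ for Independent Set in Ultra-Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

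\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\eps>0$ and every large enough constant $d$, with high probability over $G\sim G(n,d/n)$, the Sum-of-Squares (SoS) relaxation of independent set has value $(2\pm\eps)n/\sqrt d$ at every degree $D$ from $2$ up to $n/d^{O(1/\sqrt\eps)}$. Thus SoS of linear degree does not improve on the spectral bound, even in the leading constant. The previous lower bound, due to Kothari, Potechin and Xu, was $\Omega(n/(\sqrt d\,D^4))$. Our result also holds for random $d$-regular graphs, and we prove the corresponding sharp result for Max-Cut.

The proof uses neither pseudo-calibration nor graph matrices. We show that a Markov random field with a nilpotent transfer operator yields a pseudo-expectation on every locally sparse graph, and we construct such fields at the spectral threshold.
\end{abstract}

\section{Introduction}

With high probability, the independence number of $G(n,d/n)$ is $(2+o_d(1))n\log d/d$ \cite{Fri90}. No efficient algorithm is known to certify a bound close to this. Eigenvalue arguments certify $(2+o_d(1))n/\sqrt d$, and the Lov\'asz theta function does no better; see \cite{CO05} for the order of magnitude and \cite{BKM19,BT19} for the constant. The theta function is the degree-$2$ level of the Sum-of-Squares (SoS) hierarchy. We ask how much the higher levels gain.

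\paragraph{Lower bounds from pseudo-calibration}
The known answers build on the planted clique lower bound of Barak et al.\ \cite{BHK19}. Jones, Potechin, Rajendran, Tulsiani and Xu \cite{JPRTX} showed that degree-$D$ SoS has value $\Omega(n/(\sqrt d\,D^{O(1)}\log n))$ when $d$ is at least polylogarithmic. Kothari, Potechin and Xu \cite{KPX24}, whose work is the closest to ours, reached constant $d$ with the bound $\Omega(n/(\sqrt d\,D^4))$. They suggested that the loss in $D$ should be removable. Their bound drops below the true independence number once $D$ exceeds $d^{1/8}$, and it does not identify the leading constant at any degree.

For Max-Cut on sparse random graphs, Mohanty, Raghavendra and Xu \cite{MRX20} proved a lower bound at degree $4$. Higher-degree lower bounds on random regular graphs of constant degree are asked for by Yu \cite{Yu26}. Evidence from planted models that the spectral constant is a computational threshold appears in \cite{BBKMW21}.

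\paragraph{Lower bounds from pairwise independence}
A different line of work \cite{BGMT12,BCK15,KMOW17} reaches linear SoS degree for random constraint satisfaction problems whose constraints support a pairwise uniform distribution. Chan, d'Orsi and Xu \cite{CdX26} extend this to pairwise independence with non-uniform marginals. The constraint $x_ux_v=0$ supports no such distribution except the one concentrated at zero, so these theorems do not apply to it directly.

\paragraph{This work: from independence to nilpotency}
We place auxiliary variables on the edges and view each vertex as a constraint on its incident edges. Two edges at a vertex may be correlated. We require only that correlations vanish exactly after travelling a bounded distance. This is enough for a linear-degree lower bound, and it leaves enough room to reach the spectral constant.

\subsection{Our results}

\begin{definition}[Pseudo-expectations and SoS values]
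A degree-$D$ pseudo-expectation is a linear functional $\pE$ on polynomials of degree at most $D$ in $(x_v)_{v\in V}$ with $\pE 1=1$ and $\pE f^2\ge0$ whenever $\deg f\le D/2$. It satisfies the axiom $g=0$ if $\pE[fg]=0$ whenever $\deg f+\deg g\le D$. For a graph $G=(V,E)$:
\begin{itemize}
\item $\IS_D(G)$ is the maximum of $\pE\sum_v x_v$ under the axioms $x_v^2=x_v$ for $v\in V$ and $x_ux_v=0$ for $uv\in E$;
\item $\Cut_D(G)$ is the maximum of $\pE\sum_{uv\in E}(1-x_ux_v)/2$ under the axioms $x_v^2=1$.
\end{itemize}
\end{definition}

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $C$ such that for every $\eps\in(0,1)$ there is $d_0$ with the following property. Fix $d\ge d_0$, and let $G$ be $G(n,d/n)$ or a uniformly random $d$-regular graph on $n$ vertices. With probability $1-o_n(1)$, for every $D$ with $2\le D\le n/d^{C/\sqrt\eps}$,
\[
(2-\eps)\frac{n}{\sqrt d}\le \IS_D(G)\le(2+\eps)\frac{n}{\sqrt d}
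\]
and
\[
\Big(\frac12+\frac{1-\eps}{\sqrt d}\Big)|E|\le \Cut_D(G)\le\Big(\frac12+\frac{1+\eps}{\sqrt d}\Big)|E|.
\]
For $G(n,d/n)$, both lower bounds also hold when $d$ depends on $n$ and $d_0\le d\le n^{\sqrt\eps/(2C)}$.
\end{theorem}

\begin{remark}
The new content is the lower bounds. The upper bounds are standard and hold already at degree $2$. The range of $D$ is optimal up to the factor depending on $d$, because $\IS_D(G)$ equals the independence number $\alpha(G)$ once $D\ge2\alpha(G)+2$ \cite{Lau03}. We do not determine the best power of $d$ in that factor, nor the exact SoS value for small $d$.
\end{remark}

The lower bounds use only one property of the graph. Write $e(U)$ for the number of edges inside $U$.

\begin{definition}[Local sparsity]
A graph is \emph{$(K,\eta)$-sparse} if $e(U)\le(1+\eta)(|U|-1)$ for every vertex set $U$ with $1\le|U|\le K$.
\end{definition}

\begin{theorem}[Deterministic lower bound]\label{thm:det}
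Let $\eps\in(0,1)$, let $\eta=\sqrt\eps/400$, and let $\Delta$ be sufficiently large in terms of $\eps$. Let $G$ be $(K,\eta)$-sparse with maximum degree at most $\Delta$. For $2\le D\le\eta^2K/(20\Delta)$,
\[
\IS_D(G)\ge(2-\eps)\frac{|V|}{\sqrt\Delta}
\qquad\text{and}\qquad
\Cut_D(G)\ge\Big(\frac12+\frac{1-\eps}{\sqrt\Delta}\Big)|E|.
\]
\end{theorem}

\paragraph{Organization}
Section~\ref{sec:overview} sets up notation and states two technical theorems. Section~\ref{sec:laws} constructs the local distributions. Section~\ref{sec:moment} defines the pseudo-expectation, and Section~\ref{sec:psd} proves its positivity and completes the lower bounds. The appendix contains a rounding lemma, the random graph estimates and the upper bounds.

\subsection{Proof Plan}

We first design a distribution for the labels around one vertex. Multiplying copies of it over a small vertex set gives a local distribution. As in \cite{BGMT12,BCK15,KMOW17}, these local distributions are consistent on suitably \emph{closed} sets, so they define a linear functional $\pE$.

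In the pairwise independent case, \cite{BCK15,KMOW17} prove positivity by a local Gram--Schmidt process. We argue differently. We show that conditioning on a closed set never increases the degree of a function, and deduce that the moment matrix is \emph{nonsingular}. This holds along a path of models that starts at a product measure. No eigenvalue can cross zero along the path, so the moment matrix is positive semidefinite at its end.

\section{Overview of nilpotent star laws}\label{sec:overview}

An \emph{alphabet} is a finite set $\Sigma$ with a probability measure $\nu$ of full support and a $\nu$-preserving involution $\sigma\mapsto\bar\sigma$. Inner products of functions on $\Sigma$ are taken in $L^2(\nu)$. Let $\cV$ be the space of real functions of mean zero, and let $Rf(\sigma)=f(\bar\sigma)$. We write $f\otimes g$ for the operator $h\mapsto\langle g,h\rangle f$.

\begin{definition}[Star law]
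A \emph{star law} of arity $\Delta\ge2$ is an exchangeable distribution $\mu$ on $\Sigma^\Delta$ with marginals $\nu$. Its \emph{correlation operator} is the symmetric operator $T$ on $\cV$ given by
\[
\langle f,Tg\rangle=\E_\mu[f(\sigma_1)g(\sigma_2)].
\]
The law is \emph{nilpotent of order $\ell$} if $(RT)^\ell=0$.
\end{definition}

The operator $T$ carries a correlation through a vertex and $R$ carries it across an edge. Pairwise independence is the case $\ell=1$.

\paragraph{Labelings}
Let $G$ be a simple graph of maximum degree at most $\Delta$. Give every vertex $\Delta$ \emph{ports}. Each edge occupies one port at each endpoint, and each remaining port gets a loose edge with only one endpoint. Let $\cE$ be the set of all edges, loose ones included. For $A\subseteq V$, let $\cE(A)$ be the set of those with an endpoint in $A$.

A \emph{labeling} puts a symbol on every port so that the two ports of an edge show $\sigma$ and $\bar\sigma$ for some $\sigma$. It has one coordinate for each member of $\cE$. On labelings, $\E$ denotes the product measure in which these coordinates are independent and every port has law $\nu$. Let $w_v$ be the density $d\mu/d\nu^{\otimes\Delta}$ evaluated at the ports of $v$, and put
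\[
W_A=\prod_{v\in A}w_v.
\]
Let $\cP_r$ be the span of the functions that depend on at most $r$ coordinates.

\subsection{Our main technical theorems}

\begin{theorem}[Nilpotency gives a pseudo-expectation]\label{thm:psd}
Let $\mu$ be a star law of arity $\Delta$ that is nilpotent of order $\ell$. Let $G$ have maximum degree at most $\Delta$ and be $(K,\eta)$-sparse, where $0<\eta\le1/(28\ell)$. For every integer $1\le r\le\eta^2K/20$ there is a linear functional $\pE$ on $\cP_{2r}$ such that:
\begin{enumerate}
\item $\pE1=1$, and $\pE f^2\ge0$ for all $f\in\cP_r$;
\item if $A$ is a single vertex or a pair of adjacent vertices, and $f\in\cP_{2r}$ depends only on $\cE(A)$, then $\pE f=\E[fW_A]$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Star laws at the spectral threshold]\label{thm:laws}
For every $\eps\in(0,1)$ and all sufficiently large $\Delta$, each of the following is achieved by a star law of arity $\Delta$ that is nilpotent of order at most $14/\sqrt\eps$.
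\begin{enumerate}
\item[(a)] There are distinct symbols $\me$ and $\you=\overline{\me}$ with $\mu(\me,\dots,\me)\ge(2-\eps)/\sqrt\Delta$.
\item[(b)] There is a symmetric function $x:\Sigma^\Delta\to\{\pm1\}$ such that $g(\sigma)=\E_\mu[x\mid\sigma_1=\sigma]$ satisfies $\langle g,Rg\rangle\le-2(1-\eps)/\sqrt\Delta$.
\end{enumerate}
\end{theorem}

\paragraph{Where the constant $2$ comes from}
The following picture is only motivation. Pass messages for $L$ rounds. A port records outgoing messages $p_1,\dots,p_L$ and incoming messages $q_1,\dots,q_L$, and $p_{t+1}$ is the normalized sum of the messages $q_t$ at the other ports. Correlations then have finite range. A combination $\sum_ta_tp_t$ with $|a|=1$ has correlation about $2\Delta^{-1/2}\sum_ta_ta_{t+1}$ across an edge, and this can be made nearly $-2/\sqrt\Delta$.

Sums of this kind underlie Gaussian waves on trees \cite{CGHV15} and degree-$2$ solutions on sparse graphs \cite{MS16,FM17}. We need the combination to be, up to normalization, the indicator of an independent set. This is possible because nilpotency constrains only the two-port marginals, so the symbols at a vertex can be given any counts with the right mean and covariance. As in the equitable planted models of \cite{BBKMW21}, some of these counts fluctuate much less than they would for independent neighbors.

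\section{Constructing star laws at the spectral threshold}\label{sec:laws}

In this section $\eps$ is fixed, $\Delta\to\infty$, and implied constants may depend on $\eps$. Let $L$ be the least odd integer that is at least $5/\sqrt\eps$, and put
\[
\beta=\Delta^{-1/2},\qquad\theta=1-\eps/5,\qquad\gamma=\cos\frac{\pi}{L+1}.
\]
Then $2L\le14/\sqrt\eps$ and $\gamma\ge1-\eps/5$, so $\theta\gamma\ge1-2\eps/5$. Let $N$ be the shift on $\R^L$, so that $(Nq)_1=0$ and $(Nq)_t=q_{t-1}$ for $t\ge2$. Let $a\in\R^L$ be the unit vector with $a_t\propto(-1)^t\sin(\pi t/(L+1))$. It is an eigenvector of $N+N^\top$ with eigenvalue $-2\gamma$. Thus $b=\beta N^\top a$ satisfies
\begin{equation}\label{eq:ab}
a\cdot b=-\beta\gamma,\qquad|b|\le\beta.
\end{equation}

\subsection{Prescribing the correlation operator}

A \emph{density} is a nonnegative function on $\Sigma$ with $\nu$-mean one. The \emph{empirical density} of a word in $\Sigma^\Delta$ is $F(\sigma)=\#\{i:\sigma_i=\sigma\}/(\Delta\nu(\sigma))$, so that $\langle f,F\rangle=\frac1\Delta\sum_if(\sigma_i)$. For a random density $F$, let $\Cov F=\E[(F-\E F)\otimes(F-\E F)]$, an operator on $\cV$.

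Given a random empirical density $F$ with $\E F=1$, arrange the corresponding symbols in uniformly random order. The result is a star law. Expanding $\E\langle f,F\rangle\langle g,F\rangle$ shows that its correlation operator satisfies
\begin{equation}\label{eq:cov}
\Cov F=\frac1\Delta\Id+\frac{\Delta-1}{\Delta}T.
\end{equation}

Both of our alphabets will satisfy
\begin{equation}\label{eq:small}
|\Sigma|=O(1),\qquad\min_\sigma\nu(\sigma)=\Omega(\Delta^{-1/2}).
\end{equation}

\begin{lemma}[Rounding with prescribed covariance]\label{lem:round}
Assume \eqref{eq:small} and fix $c>0$. Let $F_0$ be a density with $F_0\ge c$ everywhere, and let $Q$ be symmetric on $\cV$ with $c\,\Id\preceq Q\preceq c^{-1}\Id$. For large $\Delta$ there is a random empirical density $F$ with $\E F=F_0$ and $\Cov F=Q/\Delta$, such that always $\|F-F_0\|_\infty=O(\Delta^{-1/4})$.
\end{lemma}

The proof is in Appendix~\ref{app:round}.

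\begin{proposition}[Nilpotent laws from a hidden vector]\label{prop:hidden}
Assume \eqref{eq:small}. Let $p:\Sigma\to\R^L$ and $q=Rp$ be such that $p_1,\dots,p_L,q_1,\dots,q_L$ are orthonormal in $\cV$. Put $y=p+\beta Nq$. Let $z\in\R^L$ be a finitely supported random vector with $\E z=0$ and $\E zz^\top=\theta\,\Id$, and put $F_z=1+z\cdot y$.

Suppose that on an event of probability $\rho\le1/2$ the function $F_z$ is the density of a point mass, and that off this event $\min F_z=\Omega(1)$. Then for large $\Delta$ there is a random word, coupled with $z$, whose distribution is a star law that is nilpotent of order $2L$. Its empirical density satisfies $\E[F\mid z]=F_z$ and $\|F-F_z\|_\infty=O(\Delta^{-1/4})$, and $F=F_z$ on the point-mass event.
\end{proposition}

\begin{proof}
Let $\Pi=\sum_{t<L}q_t\otimes q_t$, an orthogonal projection. On the point-mass event take $F=F_z$, which is the empirical density of a constant word. Otherwise draw $F$ from Lemma~\ref{lem:round} with
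\[
F_0=F_z,\qquad Q=\frac{\Id-\theta\Pi}{1-\rho}.
\]
Then $\E F=1$, and the law of total covariance gives
\[
\Cov F=\theta\sum_ty_t\otimes y_t+\frac1\Delta(\Id-\theta\Pi).
\]
Since $y_t=p_t+\beta q_{t-1}$, with $q_0=0$, we have $\sum_ty_t\otimes y_t=T_0+\beta^2\Pi$, where
\[
T_0=\sum_{t\le L}p_t\otimes p_t+\beta\sum_{t<L}(p_{t+1}\otimes q_t+q_t\otimes p_{t+1}).
\]
As $\beta^2=1/\Delta$, the terms in $\Pi$ cancel, and \eqref{eq:cov} gives $T=\frac{\theta\Delta}{\Delta-1}T_0$. With $p_0=q_{L+1}=0$,
\[
RT_0\,p_t=q_t+\beta p_{t-1},\qquad RT_0\,q_t=\beta q_{t+1}.
\]
So $RT$ maps each member of the list $p_L,\dots,p_1,q_1,\dots,q_L$ into the span of the later members. It vanishes on the orthogonal complement of the list. Hence $(RT)^{2L}=0$.
\end{proof}

\subsection{A star law for independent set}

\begin{proof}[Proof of Theorem~\ref{thm:laws}(a)]
\emph{The alphabet.} Let $\lambda=\sqrt{1+|b|^2}=1+o(1)$. Define $\tau$ and $\rho$ by
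\[
\frac{\tau}{1-\tau}=\frac{2\beta\gamma}{\lambda^2},\qquad\frac{\rho}{1-\rho}=2\theta\beta\gamma.
\]
Take $\Sigma=\{\me,\you\}\cup[L]^2$, with $\overline{\me}=\you$ and $\overline{(i,j)}=(j,i)$. Give $\me$ and $\you$ mass $\tau$ each, and spread the rest uniformly on $[L]^2$. Then \eqref{eq:small} holds. The function
\[
\chi=\frac{\one_{\me}-\tau}{\sqrt{\tau(1-\tau)}}
\]
is a unit vector of $\cV$ with $\langle\chi,R\chi\rangle=-\tau/(1-\tau)$. By \eqref{eq:ab} and the choice of $\tau$, we have $\|\chi\pm R\chi\|^2=2|a\pm b|^2/\lambda^2$. Therefore
\[
\chi^\pm=\frac{\lambda(\chi\pm R\chi)}{\sqrt2\,|a\pm b|}
\]
are unit vectors with $R\chi^\pm=\pm\chi^\pm$.

\emph{The messages.} Choose a regular simplex $\phi_1,\dots,\phi_L$ in $a^\perp$ with $\phi_i\cdot\phi_j=L\one_{i=j}-1$. Then $\sum_i\phi_i=0$ and $\frac1L\sum_i\phi_i\phi_i^\top=\Id-aa^\top$. Define $\psi:\Sigma\to a^\perp$ by $\psi(i,j)=\phi_i/\sqrt{1-2\tau}$ and $\psi(\me)=\psi(\you)=0$. Put
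\[
\xi^\pm=\chi^\pm a+\frac{\psi\pm R\psi}{\sqrt2}.
\]
Under $\nu$ we have $\E\psi=0$, $\E\psi\psi^\top=\Id-aa^\top$ and $\E\psi(R\psi)^\top=0$. The functions $\chi^\pm$ are constant on $[L]^2$, so they are orthogonal to all coordinates of $\psi$ and $R\psi$. Also $R\xi^\pm=\pm\xi^\pm$. It follows that the $2L$ coordinates of $\xi^+$ and $\xi^-$ are orthonormal in $\cV$.

Let $O^\pm$ be rotations of $\R^L$ with $O^\pm a=(a\pm b)/|a\pm b|$ and $\|O^\pm-\Id\|=O(\beta)$. Set
\[
p=\frac{O^+\xi^++O^-\xi^-}{\sqrt2},\qquad q=Rp=\frac{O^+\xi^+-O^-\xi^-}{\sqrt2}.
\]
The $2L$ coordinates of $p$ and $q$ are again orthonormal. For $y=p+\beta Nq$ we get the exact identity
\begin{equation}\label{eq:ay}
a\cdot y=a\cdot p+b\cdot q=\frac{|a+b|\,\chi^++|a-b|\,\chi^-}{\sqrt2}=\lambda\chi.
\end{equation}
Pointwise, $|\xi^\pm|=O(\Delta^{1/4})$, so $y=(\xi^++\xi^-)/\sqrt2+O(\Delta^{-1/4})$. Hence, uniformly on $\Sigma$,
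\begin{equation}\label{eq:phiy}
\phi_i\cdot y=\phi_i\cdot\psi+O(\Delta^{-1/4}).
\end{equation}

\emph{The hidden vector.} Let $h=(2\beta\gamma)^{-1/2}$, so that $h\lambda\chi=\one_{\me}/\tau-1$. Take
\[
z=\begin{cases}
ha&\text{with probability }\rho,\\[2pt]
-\dfrac{\rho h}{1-\rho}\,a+\sqrt{\dfrac{\theta}{1-\rho}}\;\phi_i&\text{with probability }\dfrac{1-\rho}{L},\text{ for each }i\in[L].
\end{cases}
\]
Then $\E z=0$. Since $\rho h^2/(1-\rho)=\theta$, also $\E zz^\top=\theta\,\Id$.

In the first case, \eqref{eq:ay} gives $F_z=\one_{\me}/\tau$, the density of the point mass at $\me$. In the other cases, \eqref{eq:ay}, \eqref{eq:phiy} and $\rho/\tau\to\theta$ give
\[
F_z=1-\theta\one_{\me}+\sqrt\theta\,\phi_i\cdot\psi+o(1)\ \ge\ 1-\sqrt\theta-o(1).
\]
Here we used that $\phi_i\cdot\psi$ vanishes at $\me$ and is at least $-1-o(1)$ everywhere. Proposition~\ref{prop:hidden} now yields a star law, nilpotent of order $2L$, with
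\[
\mu(\me,\dots,\me)\ge\rho=\frac{2\theta\gamma-o(1)}{\sqrt\Delta}\ge\frac{2-\eps}{\sqrt\Delta}.\qedhere
\]
\end{proof}

\subsection{A star law for Max-Cut}

\begin{proof}[Proof of Theorem~\ref{thm:laws}(b)]
As $L+1$ is even, the mean-zero functions on $[L+1]$ have an orthonormal basis whose first member is $\pm1$-valued. Identify this basis with an orthonormal basis of $\R^L$ whose first member is $a$. Evaluating at the points of $[L+1]$ gives vectors $\phi_1,\dots,\phi_{L+1}\in\R^L$ with mean zero, identity covariance, and
\[
\phi_i\cdot\phi_j=(L+1)\one_{i=j}-1,\qquad a\cdot\phi_i=\pm1.
\]
Take $\Sigma=[L+1]^2$ with the uniform measure and $\overline{(j,k)}=(k,j)$. Let $p(j,k)=\phi_j$, and let $z=\sqrt\theta\,\phi_i$ for a uniform $i$. Then
\[
F_z(j,k)=1+\sqrt\theta\,\phi_i\cdot\phi_j+O(\beta)\ge1-\sqrt\theta-o(1),
\]
so Proposition~\ref{prop:hidden} applies with $\rho=0$.

For a word in $\Sigma^\Delta$, let $i^*$ be the most frequent first entry of its symbols, taking the least one in case of a tie. Put $x=a\cdot\phi_{i^*}$. Since $F=F_z+o(1)$, we always have $i^*=i$. Thus $\E x=0$, and for $f\in\cV$,
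\[
\E[xf(\sigma_1)]=\E[x\langle f,F_z\rangle]=\sqrt\theta\,\langle f,a\cdot y\rangle.
\]
So $g=\sqrt\theta\,(a\cdot p+b\cdot q)$, and $\langle g,Rg\rangle=2\theta\,a\cdot b=-2\theta\gamma/\sqrt\Delta\le-2(1-\eps)/\sqrt\Delta$.
\end{proof}

\section{Constructing the moment matrix}\label{sec:moment}

\subsection{Trimming the random graph}

Call a vertex \emph{atypical} if its degree lies outside $[(1-\eps)d,(1+\eps)d]$. The following standard estimates are proved in Appendix~\ref{app:trim}.

\begin{lemma}[Trimming]\label{lem:trim}
Fix $\eps,\eta\in(0,1/10]$, let $d$ be sufficiently large in terms of $\eps$, and suppose $K=n/d^{8/\eta}\to\infty$. Let $G$ be $G(n,d/n)$, or a random $d$-regular graph with $d$ fixed. With high probability:
\begin{enumerate}
\item $2|E|=(1+o(1))dn$, and at most $\eps n/\sqrt d$ vertices are atypical;
\item deleting $o(n)$ vertices makes $G$ $(K,\eta)$-sparse.
\end{enumerate}
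\end{lemma}

From here to the end of the proof of Theorem~\ref{thm:psd}, we work under the hypotheses of that theorem.

\subsection{Closed sets}

Write $e(U,A)$ for the number of edges between disjoint sets $U$ and $A$.

\begin{definition}[Closed set]
A set $A\subseteq V$ is \emph{closed} if $|A|\le K/2$ and every $U\subseteq V\setminus A$ with $|U|\le K/2$ satisfies
\begin{equation}\label{eq:closed}
e(U)+e(U,A)\le(1+2\eta)|U|.
\end{equation}
\end{definition}

\begin{lemma}[Small closures]\label{lem:closure}
Every $S\subseteq V$ with $|S|\le\eta K/4$ lies in a closed set of size at most $2|S|/\eta$. The empty set, every single vertex and every pair of adjacent vertices are closed.
\end{lemma}

\begin{proof}
Among the sets $A\supseteq S$ of size at most $K$, choose one maximizing $\Phi(A)=e(A)-(1+2\eta)|A|$. By sparsity,
\[
-\eta|A|\ge\Phi(A)\ge\Phi(S)\ge-2|S|.
\]
So $|A|\le2|S|/\eta\le K/2$. For $U$ as in the definition, the inequality $\Phi(A\cup U)\le\Phi(A)$ is exactly \eqref{eq:closed}.

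If $A$ is one of the listed sets and $U\ne\emptyset$, sparsity of $A\cup U$ gives $e(U)+e(U,A)\le(1+\eta)|U|+\eta$, which implies \eqref{eq:closed}.
\end{proof}

\subsection{Conditioning on a closed set does not raise the degree}

We use the Hoeffding (Efron--Stein) decomposition $f=\sum_{I\subseteq\cE}f_I$. The component $f_I$ depends only on the coordinates in $I$ and has mean zero in each of them. If $f$ depends only on $J$, then $f_I=0$ unless $I\subseteq J$. In particular, $f\in\cP_r$ exactly when $f_I=0$ for all $|I|>r$.

\begin{lemma}[Degree lemma]\label{lem:degree}
Let $A$ be closed, and let $B\subseteq V\setminus A$ have $|B|\le K/2$. If $g$ depends only on $J\subseteq\cE$, then
\[
\E[gW_B\mid\cE(A)]\in\cP_{|J|}.
\]
Moreover, $\E[W_B\mid\cE(A)]=1$.
\end{lemma}

\begin{proof}
Decompose $w_v=\sum_Xw_{v,X}$ over the sets $X$ of ports of $v$. We have $w_{v,\emptyset}=1$, and $w_{v,X}=0$ when $|X|=1$, because $\mu$ has marginals $\nu$. When $|X|=2$, the function $w_{v,X}$ is the kernel of $T$ with respect to $\nu$. Expand $W_B$ and consider a nonzero term
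\begin{equation}\label{eq:term}
\E\Big[g\prod_{v\in B}w_{v,X_v}\ \Big|\ \cE(A)\Big].
\end{equation}
Call the ports in the sets $X_v$ \emph{used}. Call a member of $\cE$ \emph{attached} if it lies in $\cE(A)$, \emph{marked} if it lies in $J\setminus\cE(A)$, and \emph{free} otherwise. Let $H$ be the graph on $\{v\in B:X_v\ne\emptyset\}$ formed by the edges with two used ports. Every vertex of $H$ has at least two used ports. Call it \emph{plain} if it has exactly two and both lie on free edges.

\emph{Step 1: the shape of a nonzero term.} A free edge cannot have exactly one used port, since averaging over that coordinate would give zero. So plain vertices have degree two in $H$.

No path in $H$ consists of $\ell$ plain vertices. Indeed, average the factors of such vertices over the $\ell-1$ edges between them, on which no other factor depends. The result is the kernel of $T(RT)^{\ell-1}=R(RT)^\ell=0$, evaluated at the two outer ports.

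By sparsity every cycle of $H$ has more than $1/\eta>\ell$ vertices, so no cycle consists of plain vertices either. The plain vertices therefore form paths with at most $\ell-1$ vertices each.

\emph{Step 2: the size of a component.} Fix a component $C$ of $H$ with $|C|-1+k$ edges, where $k\ge0$. Let $s$ and $t$ be the numbers of attached and marked edges, respectively, that have a used port in $C$. Counting used ports gives
\begin{equation}\label{eq:excess}
0\le\sum_{v\in C}(|X_v|-2)\le2k-2+s+t.
\end{equation}
Let $P$ be the number of used ports at non-plain vertices of $C$. A vertex with $|X_v|\ge3$ has $|X_v|\le3(|X_v|-2)$. A non-plain vertex with $|X_v|=2$ has a used port on an attached or marked edge, and there are at most $s+2t$ such ports. Hence
\[
P\le3(2k+s+t)+2(s+2t)\le7(k+s+t).
\]
There are at most $P/2$ non-plain vertices. There are also at most $P/2$ maximal plain paths, since each is joined to two of the $P$ ports. Thus
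\[
|C|\le\frac{\ell P}{2}\le\frac72\,\ell\,(k+s+t).
\]

\emph{Step 3: using closedness.} The $s$ attached edges join $C$ to $A$. Applying \eqref{eq:closed} to $U=C$ gives
\[
k-1+s\le2\eta|C|\le7\eta\ell(k+s+t)\le\tfrac14(k+s+t).
\]
That is, $3(k+s)\le t+4$.

If $t=0$, then $k+s\le1$. Now \eqref{eq:excess} forces $k=1$, $s=0$ and $|X_v|=2$ throughout $C$. Then all of $C$ is plain, contradicting Step 1. So $t\ge1$. This gives $s\le(t+4)/3<t+1$, and hence $s\le t$.

\emph{Step 4: conclusion.} A marked edge has used ports in at most one component. Summing $s\le t$ over the components, at most $|J\setminus\cE(A)|$ attached edges have a used port. The term \eqref{eq:term} depends only on these edges and on $J\cap\cE(A)$, so it lies in $\cP_{|J|}$.

For $g=1$ take $J=\emptyset$. Every component needs $t\ge1$, so $H$ is empty. The only nonzero term is then the constant $1$.
\end{proof}

\subsection{The functional and its local properties}

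Call $f$ \emph{local} if it depends only on $\cE(A)$ for some closed $A$. In that case set
\begin{equation}\label{eq:def}
\pE f=\E[fW_A].
\end{equation}
This does not depend on the choice of $A$. If $A'$ is another choice, Lemma~\ref{lem:degree} gives
\[
\E[fW_{A\cup A'}]=\E\big[fW_A\,\E[W_{A'\setminus A}\mid\cE(A)]\big]=\E[fW_A],
\]
and the same holds with $A$ and $A'$ exchanged.

If $f$ is a linear combination of local functions, every component $f_I$ is local, and we set $\pE f=\sum_I\pE f_I$. This is linear in $f$ and agrees with \eqref{eq:def}. Since $2r\le\eta K/4$, Lemma~\ref{lem:closure} shows that $\pE$ is defined on all of $\cP_{2r}$.

Taking $A=\emptyset$ gives $\pE1=1$. Part 2 of Theorem~\ref{thm:psd} follows from \eqref{eq:def} and Lemma~\ref{lem:closure}. It remains to prove positivity.

\section{PSDness Analysis from the Degree Lemma}\label{sec:psd}

The \emph{moment matrix} is the matrix of the form $(f,h)\mapsto\pE[fh]$ in a fixed basis of $\cP_r$.

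\subsection{The moment matrix has no kernel}

\begin{lemma}[Nonsingularity]\label{lem:kernel}
If $\mu$ has full support, then the moment matrix is nonsingular.
\end{lemma}

\begin{proof}
Suppose that $0\ne f\in\cP_r$ satisfies $\pE[fh]=0$ for all $h\in\cP_r$. Choose an inclusion-maximal $I$ with $f_I\ne0$. Let $S$ be the set of all endpoints of members of $I$, so that $|S|\le2r$. By Lemma~\ref{lem:closure} there is a closed set $A\supseteq S$ with $|A|\le4r/\eta$. Since $|A|+r\le5r/\eta\le\eta K/4$, for every $J\subseteq\cE$ with $|J|\le r$ there is a closed set $A_J\supseteq A$ with $J\subseteq\cE(A_J)$. Define
\[
f^A=\sum_{|J|\le r}\E\big[f_JW_{A_J\setminus A}\mid\cE(A)\big].
\]
By Lemma~\ref{lem:degree}, $f^A\in\cP_r$.

Let $h$ be any function that depends only on $\cE(A)$, \emph{of any degree}. Each $f_Jh$ is local, and
\begin{equation}\label{eq:proj}
\pE[fh]=\sum_{|J|\le r}\E[f_J\,h\,W_{A_J}]=\E[f^Ah\,W_A].
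\end{equation}
Take $h=f^A$, which lies in $\cP_r$. The left side is zero, so $\E[(f^A)^2W_A]=0$. As $W_A>0$ everywhere, $f^A=0$. Hence \eqref{eq:proj} vanishes for every such $h$.

Now take $h=f_I/W_S$, which depends only on $\cE(S)\subseteq\cE(A)$. We obtain
\[
0=\sum_{|J|\le r}\E\big[f_J\,f_I\,W_{A_J\setminus S}\big].
\]
The weight $W_{A_J\setminus S}$ does not depend on any coordinate in $I$, because all their endpoints lie in $S$. If $J\not\supseteq I$, averaging over a coordinate of $I\setminus J$ shows that the term is zero. If $J\supsetneq I$, then $f_J=0$ by maximality. The only remaining term is $\E[f_I^2\,W_{A_I\setminus S}]$, which is positive. This is a contradiction.
\end{proof}

\subsection{Interpolating from the product measure}

\begin{proof}[Proof of Theorem~\ref{thm:psd}]
For $s\in[0,1]$ let $\mu_s=(1-s)\nu^{\otimes\Delta}+s\mu$. This is a star law with correlation operator $sT$, so it is nilpotent of order $\ell$. It has full support when $s<1$.

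Let $M_s$ be the moment matrix built from $\mu_s$. Closed sets do not depend on $s$, so the entries of the symmetric matrix $M_s$ are polynomials in $s$. At $s=0$ we have $\pE=\E$, so $M_0$ is positive definite. By Lemma~\ref{lem:kernel}, $M_s$ is nonsingular for all $s<1$. By continuity of the least eigenvalue, $M_s\succ0$ for $s<1$, and therefore $M_1\succeq0$.
\end{proof}

\subsection{Wrapping up the lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The laws of Theorem~\ref{thm:laws} have order $\ell\le14/\sqrt\eps$, so $\eta=\sqrt\eps/400\le1/(28\ell)$. Apply Theorem~\ref{thm:psd} with $r=D\Delta$. In both cases below, $x_v$ is a function of the ports of $v$, so every polynomial of degree at most $D$ in the $x_v$ lies in $\cP_r$. Substitution thus gives a degree-$D$ pseudo-expectation. It satisfies every axiom that holds for all labelings.

For independent set, use law (a), and let $x_v$ be the indicator that all ports of $v$ show $\me$. Then $x_v^2=x_v$. For an edge $uv$ we have $x_ux_v=0$, since the port opposite to $\me$ shows $\you$. Finally,
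\[
\pE x_v=\E[x_vw_v]=\mu(\me,\dots,\me)\ge(2-\eps)/\sqrt\Delta.
\]

For Max-Cut, use law (b), and let $x_v$ be the function $x$ evaluated at the ports of $v$. The endpoints of an edge $uv$ share exactly one coordinate. Conditioning on it gives
\[
\pE[x_ux_v]=\E[x_uw_u\,x_vw_v]=\langle g,Rg\rangle\le-2(1-\eps)/\sqrt\Delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}]
It suffices to treat $\eps\le1/10$ and to prove the bounds with error $O(\eps)$, where the implied constant is absolute. Rescaling $\eps$ then changes only $C$. Put
\[
\eta=\sqrt\eps/400,\qquad K=n/d^{8/\eta},\qquad\Delta=\lfloor(1+\eps)d\rfloor.
\]
If $C$ is a large enough absolute constant, then $K\ge\sqrt n$ for large $n$ throughout the stated range of $d$. For $d\ge d_0$ we also have $\eta^2K/(20\Delta)\ge n/d^{C/\sqrt\eps}$.

Delete the atypical vertices and the $o(n)$ vertices given by Lemma~\ref{lem:trim}. With high probability, the remaining induced subgraph $G'$ has at least $(1-2\eps)n$ vertices and satisfies the hypotheses of Theorem~\ref{thm:det}. Setting $x_v=0$ on the deleted vertices gives
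\[
\IS_D(G)\ge\IS_D(G')\ge\frac{(2-\eps)(1-2\eps)n}{\sqrt{(1+\eps)d}}=(2-O(\eps))\frac n{\sqrt d}.
\]

Each vertex of $G'$ has degree at least $(1-\eps)d$ in $G$, so the deleted vertices have total degree at most $4\eps dn$. Hence $G'$ keeps a $1-O(\eps)$ fraction of the edges. Give the deleted vertices independent uniform signs, so that every deleted edge contributes $1/2$. This gives $\Cut_D(G)\ge\big(\frac12+\frac{1-O(\eps)}{\sqrt d}\big)|E|$.
\end{proof}

\appendix
\section{Deferred details}

\subsection{Proof of Lemma~\ref{lem:round}}\label{app:round}

We use the rounding rule known as triangular dither \cite{GS93}. Write a real number as $j+\delta$ with $j\in\mathbb Z$ and $|\delta|\le1/2$. Round it to $j\pm1$ with probability $\frac12(\frac12\pm\delta)^2$, and to $j$ otherwise. The result has mean $j+\delta$ and variance exactly $1/4$, and it moves by at most $3/2$.

Fix $\sigma_0\in\Sigma$. Given a function $F'$ of $\nu$-mean one, round the numbers $\Delta\nu(\sigma)F'(\sigma)$ independently for $\sigma\ne\sigma_0$. Choose the count of $\sigma_0$ so that the total is $\Delta$, and divide the counts by $\Delta\nu$ to obtain $F$.

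The error $F-F'$ has mean zero, and by \eqref{eq:small} its sup norm is $O(\Delta^{-1/2})$. Its covariance $Q_0$ does not depend on $F'$:
\[
\langle f,Q_0f\rangle=\frac1{4\Delta^2}\sum_{\sigma\ne\sigma_0}\big(f(\sigma)-f(\sigma_0)\big)^2=O(\Delta^{-3/2})\|f\|^2.
\]
Here we used $\|f\|_\infty=O(\Delta^{1/4})\|f\|$, which also follows from \eqref{eq:small}.

For large $\Delta$ we may therefore write $Q/\Delta-Q_0=\sum_i\kappa_i\,f_i\otimes f_i$, with the $f_i$ orthonormal in $\cV$ and $0\le\kappa_i=O(1/\Delta)$. Apply the rounding to
\[
F'=F_0+\sum_i\pm\sqrt{\kappa_i}\,f_i,
\]
with independent uniform signs. Then $\E F=F_0$, $\Cov F=Q/\Delta$ and $\|F-F_0\|_\infty=O(\Delta^{-1/4})$. As $F_0\ge c$, all counts are nonnegative for large $\Delta$. \qed

\subsection{Proof of Lemma~\ref{lem:trim}}\label{app:trim}

Part 1 is trivial for regular graphs. In $G(n,d/n)$, the edge count is binomial, and Chernoff's bound shows that the expected number of atypical vertices is at most $2ne^{-\eps^2d/4}\le\eps n/(2\sqrt d)$. Changing one vertex pair changes this number by at most two, so its variance is at most $2dn$ by the Efron--Stein inequality. Since $K\to\infty$ implies $d^2=o(n)$, Chebyshev's inequality gives part 1.

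For part 2, any $m\le n$ given vertex pairs are all edges with probability at most $(2d/n)^m$. This is clear in $G(n,d/n)$. In the configuration model the probability is at most $d^{2m}/(dn-2m)^m\le(2d/n)^m$. For fixed $d$ that model is simple with probability bounded away from zero \cite{Wor99}, so high-probability statements transfer to random regular graphs.

For $s\le K$, the probability that some $s$ vertices span at least $m=\lceil(1+\eta/2)s\rceil$ edges is at most
\[
\Big(\frac{en}s\Big)^s\Big(\frac{eds}n\Big)^m
\le\Big[e\,(ed)^{1+\eta/2}(s/n)^{\eta/2}\Big]^s
\le\Big[\tfrac12(s/K)^{\eta/2}\Big]^s.
\]
The last step uses $(K/n)^{\eta/2}=d^{-4}$ and $d\ge7$. The sum over $1\le s\le K$ tends to zero by dominated convergence.

The expected number of cycles of length at most $3/\eta$ is $O(d^{6/\eta})=o(n)$. Delete one vertex from each. In what remains, a set with $|U|<2/\eta+2$ spans a forest. A set with $2/\eta+2\le|U|\le K$ has $e(U)\le(1+\eta/2)|U|\le(1+\eta)(|U|-1)$. \qed

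\subsection{The upper bounds in Theorem~\ref{thm:main}}

We include the standard Bethe Hessian argument; compare \cite{FM17,BT19}. It suffices to treat $D=2$ and $\eps\le1/10$, with error $O(\eps)$. Let $A_G$ be the adjacency matrix and $D_G$ the diagonal matrix of the degrees $d_v$. Put
\[
t=(1+\eps)\sqrt d,\qquad H=\Id+A_G/t+(D_G-\Id)/t^2.
\]
We claim that $H\succ0$ with high probability.

For random regular graphs, Friedman's theorem \cite{Fri08} says that the least eigenvalue of $A_G$ is at least $-2\sqrt{d-1}-o(1)$. The claim follows because $t+(d-1)/t>2\sqrt{d-1}$.

For $G(n,d/n)$ with fixed $d>1$, Bordenave, Lelarge and Massouli\'e \cite{BLM18} show that with high probability the non-backtracking matrix $B_G$ has one eigenvalue $d+o(1)$, and all others have modulus at most $\sqrt d+o(1)$. The Ihara--Bass formula \cite{Bas92} states that
\[
\det(\Id-zB_G)=(1-z^2)^{|E|-n}\det\big(\Id-zA_G+z^2(D_G-\Id)\big).
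\]
So the last determinant has no zero in $[-1/t,0]$, and the claim follows by continuity from $z=0$.

\paragraph{Independent set}
Let $\pE$ satisfy the axioms, so that $0\le\pE x_v\le1$. Let $x'$ be $x$ with the atypical coordinates set to zero. Put $\bar x=\pE x'$ and $m=\sum_v\bar x_v$.

At a typical vertex, $H_{vv}\le2$ and $(H\one)_v\ge(1-\eps)d/t$. For large $d$ we also have $\one^\top H\one\le(1+\eps)dn/t$. The axioms, positivity and Cauchy--Schwarz give
\[
2m\ge\pE[x'^\top Hx']\ge\bar x^\top H\bar x\ge\frac{(\one^\top H\bar x)^2}{\one^\top H\one}\ge\frac{(1-\eps)^2d\,m^2}{(1+\eps)\,tn}.
\]
Hence $m\le(2+O(\eps))n/\sqrt d$. The atypical vertices add at most $\eps n/\sqrt d$.

\paragraph{Max-Cut}
We have $0\le\pE[x^\top Hx]=\operatorname{tr}H+\frac2t\sum_{uv\in E}\pE[x_ux_v]$, and $\operatorname{tr}H\le2n$ with high probability. Therefore
\[
\Cut_2(G)\le\frac{|E|}2+\frac{tn}2=\Big(\frac12+\frac{1+\eps+o(1)}{\sqrt d}\Big)|E|.
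\]
This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
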